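\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\title{Comparing mapping classes in unbounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conjugacy problem for mapping class groups of punctured oriented surfaces is considered with the surface being part of the input. It is shown to be polynomial-time equivalent to the graph isomorphism problem, and hence solvable in quasi-polynomial time. Canonical reduction systems are computed, and conjugacy of pseudo-Anosov classes is decided, in time polynomial in both the length of the input and the complexity of the surface.
\end{abstract}

\section{Introduction}
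Groups often come in families. An algorithm serving a whole family should be judged by its dependence on the parameter of the family as well as on the length of the input. The symmetric groups and the groups $\mathrm{GL}(n,\mathbb Q)$ set the standard. In both cases conjugacy is decided by comparing canonical forms, in time polynomial in $n$ and the size of the input together.

Mapping classes also have a canonical form, and W.\,Thurston asked for a way to compute it and to use it for the conjugacy problem \cite[Problem 20]{thurston}. The conjugacy problem is decidable \cite{hemion,mosher}. On a fixed surface conjugators have linearly bounded length \cite{mm,tao}, and the problem lies in $\mathrm{NP}\cap\mathrm{coNP}$ \cite{bell2}. M.\,Bell and R.\,Webb announced a polynomial-time solution whose constants are exponential in the complexity of the surface (see \cite{sw}). The complexity of the problem when the genus varies has remained open.

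We determine it for punctured oriented surfaces: the problem is exactly as hard as graph isomorphism (Theorem~\ref{main}). All the difficulty lies in the graph along which the pieces of the canonical form are glued. The pieces themselves can be found and compared in polynomial time (Theorem~\ref{pieces}).

The approach comes from I.\,Dynnikov's paper \cite{dyn} on counting intersections of normal curves. Two of its ideas are used.
\begin{itemize}
\item Two curves can be simplified in parallel until they disagree, and a disagreement contributes a product of widths to their intersection number. We read this backwards. A triangulation whose intersection with an invariant lamination is tiny never disagrees with it, so it tells us which linear problem the lamination solves.
\item Mapping classes can be presented by intersection matrices, which can be multiplied quickly. This gives access to powers with exponentially large exponents, in which reducing curves become visible.
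\end{itemize}

The closest earlier results that are uniform in the surface are the following. F.\,Baroni \cite{baroni} decides the Nielsen--Thurston type in polynomial time, extending the fixed-surface algorithm of \cite{bw}. D.\,Margalit, B.\,Strenner, S.\,Taylor, and S.\,\"O.\,Yurtta\c s \cite{msty} compute the invariant foliations of a pseudo-Anosov word. Our Proposition~\ref{compute-F} is a version of their theorem for flip sequences, with a different proof. It is also related to the sign stability of \cite{ik}.

Several other ingredients are known. Cutting along flip sequences and the linear programming bound for a reducing curve are due to Bell \cite{bell1}. The rounding step follows \cite{ft}. Unicorn arcs come from \cite{hpw}, and Bell's program \texttt{curver} uses them to find invariant arcs of periodic maps. Conjugacy invariants read along a separatrix go back to L.\,Mosher \cite{mosher}, and their acceleration follows A.\,Zorich \cite{zorich}. The lower bound is analogous to the one for the homeomorphism problem of $3$-manifolds in \cite{lack-survey}.

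The results are stated in Section~\ref{present-sec}. Sections~\ref{conv-sec}--\ref{band-sec} contain preliminaries. Reducible, periodic, and pseudo-Anosov classes are treated in Sections~\ref{red-sec}--\ref{pa-sec}, and the theorems are proved in Section~\ref{compare-sec}. Section~\ref{concl-sec} records what is left open.

\section{Flip presentations and complexity}\label{present-sec}
A \emph{surface} is a closed oriented surface $M$ with a finite set $\mathscr P$ of punctures such that every component of $M\setminus\mathscr P$ is punctured and has negative Euler characteristic. Homeomorphisms preserve the orientation and may permute the punctures. Triangulations have vertex set $\mathscr P$, may contain self-folded triangles, and have $N=-3\chi(M\setminus\mathscr P)$ edges.

\begin{defi}
A \emph{flip presentation} is a sequence of triangulations $T=T_0,\ldots,T_\ell$, each obtained from the previous one by a flip, together with a combinatorial isomorphism $T_\ell\to T$. It presents the mapping class $f$ that induces this isomorphism. Its \emph{size} is $N+\ell$.
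\end{defi}

The flip distance between two triangulations is at most their intersection number \cite{dp}. Hence a word in the usual twist and half-twist generators yields a flip presentation of size polynomial in $N$ and the length of the word.

\begin{theo}\label{main}
There is a polynomial-time algorithm that assigns to a flip presentation of a mapping class $f$ a finite graph $G(f)$, so that $f$ and $f'$ are conjugate if and only if $G(f)\cong G(f')$. Conversely, graph isomorphism reduces in polynomial time to the conjugacy of two multitwists on the same triangulated surface.
\end{theo}

\begin{theo}\label{pieces}
The canonical reduction system of $f$, its screw numbers, and the stretch factors of the pseudo-Anosov pieces can be computed in time polynomial in $N+\ell$. Conjugacy of pseudo-Anosov or periodic classes of connected surfaces can be decided in polynomial time.
\end{theo}

L.\,Babai's quasi-polynomial algorithm for graph isomorphism \cite{babai} now gives the following.

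\begin{coro}
Conjugacy of two mapping classes presented with total size $n$ is decidable in time $\exp\bigl((\log n)^{O(1)}\bigr)$. It is decidable in polynomial time if and only if graph isomorphism is.
\end{coro}

\section{Notation, conventions, and tools}\label{conv-sec}
A quantity is \emph{small} if it is at most $(N+\ell)^C$, and \emph{moderate} if it is at most $2^{(N+\ell)^C}$, where $C$ is an absolute constant. A \emph{form} is a linear form with integer coefficients. Its \emph{norm} is the sum of their absolute values.

We fix a complete hyperbolic metric of finite area on $M\setminus\mathscr P$ and take arcs and curves to be geodesic. Punctures lift to \emph{vertices} on the circle at infinity. A \emph{multicurve} is a non-empty union of disjoint, pairwise non-isotopic, essential, non-peripheral simple closed curves. The number of crossings of $\beta$ with $T$ is denoted by $|\beta|$, and the geometric intersection number by $i(\cdot,\cdot)$.

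A \emph{lamination} is a compactly supported measured lamination, to which weighted peripheral loops may be added. The normal coordinates $x_e=i(x,e)$ identify laminations with the cone $\mathscr K\subset\mathbb R^N$ on which all \emph{corner forms} $x_a+x_b-x_c$ of triangles are non-negative. Points with even coordinates are unions of disjoint curves. There are no peripheral loops if and only if some corner form vanishes at every puncture.

We use the Nielsen--Thurston theory as presented in \cite{fm}, and four more facts.
\begin{itemize}
\item[(F1)] A periodic class of a connected surface has order at most $2N$, since an orbifold with a cusp and $\chi<0$ has $\chi\leqslant-1/6$.
\item[(F2)] A stretch factor is at least $2^{1/(2N)}$ \cite{penner}.
\item[(F3)] An increasing chain of essential subsurfaces has at most $2N$ strict inclusions. So, for any family $c$ of closed curves, the subsurface filled by $c,f(c),\ldots,f^{2N}(c)$ is $f$-invariant.
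\item[(F4)] Let the stabilizer of a vertex $v=\infty$ be generated by $z\mapsto z+1$. A lift of a simple geodesic that does not end at $v$ has endpoints at most $1$ apart. So it crosses at most one edge from each orbit of edges issuing from $v$, and at most two from any other orbit of the stabilizer.
\end{itemize}

Each of the following tasks takes time polynomial in the bit size of its input, which includes $N$.
\begin{itemize}
\item[(T1)] Computing the intersection number of two systems of disjoint curves and arcs from their normal coordinates (\cite[Theorem 10.6]{dyn}, \cite[Theorem 1.1]{lack}). As in \cite[Section 6]{dyn}, this computes the intersection matrix $\langle T,g_1g_2(T)\rangle$ from $\langle T,g_1(T)\rangle$ and $\langle T,g_2(T)\rangle$. Its entries are at most $O(N^2)$ times the product of the largest entries of the factors.
\item[(T2)] Listing the total weights of the orbits of a system of isometries between integer intervals, for a piecewise constant vector-valued weight \cite{aht}. This splits a normal curve into components, and follows a strand until it first meets a given segment of an edge.
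\item[(T3)] Writing the sequence of edges crossed by a normal curve or arc, its \emph{crossing word}, as a straight-line program \cite{en,sss}. For words so compressed: extracting subwords, counting letters, finding common prefixes and occurrences, and reducing freely or cyclically \cite{lohrey,schleimer}. In particular, we can tighten a concatenation of pieces of known curves and follow oriented arcs through flips.
\item[(T4)] Given $y\in\mathbb Q^N$ and an integer $Q>1$, finding an integer $1\leqslant q\leqslant2^{N^2}Q^N$ and $\delta\in\mathbb Z^N$ with $\|qy-\delta\|_\infty\leqslant1/Q$ \cite{lll}.
\item[(T5)] Finding a relative interior point of a rational polyhedral cone \cite{gls}, and solving linear inequalities over a real number field whose degree counts as part of the input size \cite{beling}.
\end{itemize}

\section{Flips, cuts, and screw numbers}\label{cut-sec}
For a lamination $x$ and vertices $p,q$, let $d_x(p,q)$ be the measure of the lifted leaves that separate $p$ from $q$. Since leaves do not cross, any four vertices $p,u,q,v$ in this cyclic order satisfy
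\begin{equation}\label{ptolemy}
d_x(p,q)+d_x(u,v)=\max\bigl(d_x(p,u)+d_x(q,v),\,d_x(p,v)+d_x(q,u)\bigr).
\end{equation}

\begin{lemm}\label{forms}
If the geodesic $pq$ crosses $n$ edges, then $d_x(p,q)$ is a maximum of forms in $x$ of norm at most $2n+1$. For a weighted multicurve $\gamma$ we have $|i(x,\gamma)-i(y,\gamma)|\leqslant8|\gamma|\cdot\|x-y\|_\infty$.
\end{lemm}

\begin{proof}
Let $uv$ be the first edge crossed. Then $pu$ and $pv$ are edges, while $qu$ and $qv$ cross fewer than $n$ edges. The first claim follows from \eqref{ptolemy} by induction.

For the second, we may assume that $\gamma$ is one curve, represented by a deck transformation $g$. Let $p$ be a vertex of a triangle crossed by the axis of $g$. The number $i(x,\gamma)$ is the translation length of $g$ in the tree dual to $x$, which equals $\max\bigl(0,d_x(p,g^2p)-d_x(p,gp)\bigr)$. The two geodesics involved cross at most $2|\gamma|$ and $|\gamma|$ edges.
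\end{proof}

Formula \eqref{ptolemy} describes how coordinates change under a flip. Choosing the larger term at each of the $\ell$ flips defines a cone in $\mathscr K$, called a \emph{cell}, on which $f$ acts by an integer matrix. The rows of this matrix and the forms defining the cell have norm at most $4\cdot3^\ell$.

For a multicurve $\gamma$, let $M_\gamma$ be obtained by cutting $M$ along $\gamma$ and collapsing each boundary circle to a new puncture. New punctures come in pairs. Put $Z(\gamma)=\{x\in\mathscr K:i(x,\gamma)=0\}$.

\begin{lemm}\label{cut}
Given $\gamma$, one can compute in polynomial time a triangulation $T_\gamma$ of $M_\gamma$ with $N$ edges, and an integer linear map from its cone of laminations onto $Z(\gamma)$. If $f(\gamma)=\gamma$, one can also compute a presentation of the induced class $f_\gamma$ with at most $\ell$ flips.
\end{lemm}

\begin{proof}
The multicurve cuts each triangle into one central piece, which meets all three sides, and corner pieces. The corner pieces assemble into strips that join sides of central pieces. No strip closes up, as $\gamma$ has no parallel or peripheral components. In $M_\gamma$ the central pieces become the triangles of $T_\gamma$, and the strips become its edges.

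By (T2) we find the ends of each strip and the number of segments of each edge of $T$ that cross it. These numbers form the matrix of the required linear map.

Consider the quadrilateral of a flip. If no strand of $\gamma$ joins two opposite sides, its two central pieces are adjacent, and $T_\gamma$ undergoes a flip. Otherwise $\gamma$ separates them, and $T_\gamma$ does not change.
\end{proof}

Call an invariant multicurve $\Gamma$, or the empty set, \emph{adequate} if the first return map of $f_\Gamma$ to every component is periodic or pseudo-Anosov. Let $\gamma\subset\Gamma$ be a curve, and let $f^k$ preserve it and its two sides. The ends of a lift $\widetilde\gamma$ cut the circle at infinity into two lines, on which the stabilizer of $\widetilde\gamma$ acts by integer translations. A lift of $f^k$ preserving $\widetilde\gamma$ has a translation number on each line. Their difference divided by $k$ is the \emph{screw number} $s(f,\gamma)$. The sign is chosen so that the Dehn twist along $\gamma$ has screw number $1$. The following properties are classical (see \cite{fm,mat}).
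\begin{itemize}
\item[(S1)] Both translation numbers are integers if, on each piece adjacent to $\gamma$, the class $f^k$ is the identity or fixes the prongs at $\gamma$. Hence $s(f,\gamma)$ is a fraction with denominator at most $(2N)^3$.
\item[(S2)] Composing $f$ with a multitwist along $\Gamma$ adds to $s(f,\gamma)$ the mean of its exponents over the orbit of $\gamma$.
\item[(S3)] The canonical reduction system is obtained from $\Gamma$ by deleting the curves that have screw number zero and periodic pieces on both sides.
\end{itemize}

\begin{lemm}\label{glue}
Let $\Gamma,\Gamma'$ be the canonical reduction systems of $f,f'$. These classes are conjugate if and only if some homeomorphism conjugates $f_\Gamma$ to $f'_{\Gamma'}$ and matches the pairs of new punctures, preserving screw numbers.
\end{lemm}

\begin{proof}
Necessity is clear. Conversely, such a homeomorphism is induced by some $h:M\to M'$. The classes $hfh^{-1}$ and $f'$ agree after cutting, so they differ by a multitwist along $\Gamma'$ \cite[Proposition 3.20]{fm}. By (S2) its exponents sum to zero over each orbit. Conjugation by twists along $\Gamma'$ changes the exponents by an arbitrary vector with zero orbit sums, so it can remove the multitwist.
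\end{proof}

\begin{lemm}\label{screw}
The screw numbers along a given adequate multicurve can be computed in polynomial time.
\end{lemm}

\begin{proof}
Let $w$ be the crossing word of $\gamma$, let $e$ be an edge crossing $\gamma$, and let $f^K$ preserve $\gamma$ and its sides. We work in the tree dual to the lift of $T$. A lift of an arc that crosses $\widetilde\gamma$ runs along the axis of $\widetilde\gamma$ from the projection of its left end to the projection of its right end. Both projections are monotone and commute with the unit translation.

For a lift of $e$ this overlap is $O(1)$ periods long. Therefore, for a lift of $f^K(e)$ crossing $\widetilde\gamma$, its signed length is $Ks(f,\gamma)+O(1)$ periods. A lift that does not cross $\widetilde\gamma$ follows it for $O(1)$ periods, since the arc is simple. All these constants are absolute.

Thus the largest power of $w^{\pm1}$ in the crossing word of $f^K(e)$ is $K|s(f,\gamma)|+O(1)$. When this power is large, the side to which the arc leaves the axis gives the sign. Both are found by (T3). By (S1), a small $K$ determines $s(f,\gamma)$ exactly.
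\end{proof}

\section{Band systems}\label{band-sec}
Cut a lamination or an arc along finitely many transverse segments, called \emph{bases}, and group the pieces into \emph{bands} of parallel ones. Each side of a base is divided, by \emph{division points}, into ends of bands. For an arc every strand has width $1$, and its first and last pieces are bands with one free end. Taking the edges of $T$ as bases gives a system with $O(N)$ bands. We assume there are no closed leaves.

A \emph{step} shortens a base from a chosen end. The last bands on its two sides are distinct, since otherwise a leaf would close up. The wider one is the \emph{winner} and the other is the \emph{loser}. We remove the last segment of the base, of length equal to the width of the loser, and prolong the loser along the winner. The winner becomes narrower by that amount. In case of a \emph{tie} the two bands merge. Widths never increase.

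A \emph{run} is a maximal sequence of consecutive steps with the same winner.

\begin{lemm}\label{runs}
Suppose there are $d$ bands, one base is being shortened, and all widths that occur lie in $[w,W]$. Then there are $O(d^2\log(2W/w))$ runs. Each of them can be performed with $O(d)$ arithmetic operations, including one division with remainder.
\end{lemm}

\begin{proof}
There are at most $d$ ties. Consider $d+1$ consecutive runs with no tie, and let the $j$th one reduce the width of its winner from $w_j$ to $w_j'$. The next run begins by subtracting $w_j'$. If that run does not halve its winner, then
$$w_j'\leqslant w_{j+1}-w_{j+1}'<w_{j+1}'.$$
If none of the runs halves its winner, the numbers $w_j'$ increase, so the $d+1$ winners are distinct. This is impossible. Each band can be halved at most $\log_2(W/w)$ times, which gives the bound.

If the other end of the winner lies on the opposite side of the same base, the ends following it lose in cyclic order. A full cycle only subtracts the sum of their widths from the winner, so all full cycles are done by one division. Otherwise every loser leaves that side, and no end loses twice.
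\end{proof}

Let $\alpha,\beta$ be oriented arcs. A crossing point is a \emph{record} if the initial segments of $\alpha$ and $\beta$ ending there have no other common point. The union of these two segments is an essential simple arc, called a \emph{unicorn arc}.

\begin{lemm}\label{records}
Let $\alpha$ be an edge of $T$, and let $\beta$ be an edge of a triangulation $L$ flips away. Their unicorn arcs can be listed in time polynomial in $N+L$.
\end{lemm}

\begin{proof}
After a record, the next one is the first crossing of $\beta$ with the earlier part of $\alpha$. So (T2) and (T3) produce the unicorn arcs one at a time, and it remains to bound their number.

Take the band system of $\beta$ with the single base $\alpha$, and shorten $\alpha$ from its terminal end. The records are the successive positions of the end of the band that contains the beginning of $\beta$. The widths are integers at most $2^{O(L)}$. By Lemma~\ref{runs}, it suffices to bound the number $k$ of times this band loses in one run.

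Suppose $k\geqslant3$. Then $\beta$ spirals along the closed curve $\delta$ formed by the core of the winner and a segment of $\alpha$. In the annular cover of $\delta$, some lifts of $\alpha$ and $\beta$ meet at least $k$ times. Lifts of simple geodesics meet at most twice unless $\delta$ is non-peripheral and both lifts cross the core of the cover.

A non-peripheral curve crosses at least two edges of any triangulation. So consecutive triangulations in the flip sequence share an edge crossing $\delta$. Lifts of these edges join the two given lifts by a chain of at most $L+2$ core-crossing arcs in which neighbors are disjoint. The intersection number grows by at most one at each link, so $k\leqslant L+2$.
\end{proof}

\section{Reducing classes of infinite order}\label{red-sec}
In this section and the next two, $M$ is connected.

\begin{prop}\label{reduce}
There is a polynomial-time algorithm that either outputs an invariant multicurve or fails. It does not fail if $f$ is reducible and has infinite order.
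\end{prop}

\begin{proof}
The output will be verified, so we may assume that $f$ is reducible and of infinite order.

\smallskip\noindent\emph{Step 1: a bound.}
Take a cell containing an invariant multicurve, and let $A$ be its matrix. Impose $Ay=y$, and impose the vanishing of those corner forms that vanish on the multicurve. We get a non-zero cone defined by forms of moderate norm. By Cramer's rule it contains a non-zero point $\gamma$ with even coordinates and $|\gamma|\leqslant B$, for an explicit moderate $B$. This is an invariant weighted multicurve. The algorithm knows $B$ but not $\gamma$.

\smallskip\noindent\emph{Step 2: a long curve that nearly misses $\gamma$.}
Let $R\geqslant5$ be a moderate integer, to be chosen below, and put $K_0=4NR\cdot(2N^2)!$. Using (T1), compute the matrices $\langle T,f^K(T)\rangle$ along the square-and-multiply chain for $K_0$. Stop as soon as an entry exceeds $R$. Until then all entries are moderate.

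We claim that this happens. Suppose $f$ has a pseudo-Anosov piece. Then $f^m(F)=\lambda F$ for a lamination $F$ and some $m\leqslant N$. By Lemma~\ref{forms}, some edge $e$ has $2|f^{-K_0}(e)|+1\geqslant\lambda^{K_0/m}\geqslant2^{4NR}$, where the last inequality uses (F2). If there is no such piece, then $f^{(2N^2)!}$ is a non-trivial multitwist by (F1). An edge crossing a twist curve then meets its image under $f^{K_0}$ at least $4NR-5$ times. The claim follows in both cases.

We obtain an edge $e$ for which $\beta=f^K(e)$ has $|\beta|>R$. A regular neighborhood of the closure of $e$, with the punctures removed, is a pair of pants. Let $c_0$ consist of its non-peripheral boundary curves, so that $|c_0|\leqslant2N$. Compute $c=f^K(c_0)$ by (T1).

The edges of $T$ meet the pair of pants around $\beta$ in at most $|c|/2+N$ simple arcs. Each of these crosses $\beta$ at most twice. Hence $|\beta|\leqslant|c|+2N$, and the largest coordinate $X$ of $c$ is at least $(R-2N)/N$. On the other hand, the invariance of $\gamma$ gives
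$$i(c,\gamma)=i(c_0,\gamma)\leqslant2NB.$$

\smallskip\noindent\emph{Step 3: rounding.}
Apply (T4) to $y=c/X$ with $Q=32B$, obtaining $q$ and $\delta$. Each corner form takes at $\delta$ an integer value within $3/Q$ of its value at $qy$. So $\delta\in\mathscr K$, and $\delta$ has no peripheral loops. Also $\delta\ne0$, since one coordinate of $y$ equals $1$. By Lemma~\ref{forms},
$$i(\delta,\gamma)\leqslant\frac{2NBq}X+\frac{8B}Q.$$
The bound on $q$ does not depend on $R$, so a moderate $R$ makes the right side less than $1/2$. Since $i(2\delta,\gamma)$ is an integer, it vanishes. Replace $\delta$ by the multicurve underlying $2\delta$.

\smallskip\noindent\emph{Step 4: an invariant curve.}
The subsurface $\Sigma$ filled by $\delta,\ldots,f^{2N}(\delta)$ is invariant by (F3). It is proper, because none of these curves crosses $\gamma$. Let $\eta$ be a non-peripheral boundary curve of $\Sigma$. Its orbit is a multicurve.

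By Lemma~\ref{cut}, the cone $Z=\bigcap_{j=0}^{2N}Z(f^j(\delta))$ is the projection of an explicit polyhedral cone. So (T5) finds a point $z$ with even coordinates in the relative interior of $Z$. The curve $\eta$ belongs to $Z$ and crosses no element of $Z$. For small $\varepsilon>0$ we have $z-\varepsilon\eta\in Z$. Therefore $z$ is the disjoint union of $z-\varepsilon\eta$ and $\varepsilon\eta$, and $\eta$ is a component of $z$.

List the non-peripheral components of $z$ by (T2). For each of them, test by (T1) whether its orbit consists of at most $N$ disjoint curves. At least one passes the test.
\end{proof}

\section{Periodic classes}\label{per-sec}
By (F1), the class $f$ is periodic if and only if $f^n(T)=T$ for some $1\leqslant n\leqslant2N$. This is checked by (T1). A periodic class is represented by a homeomorphism of finite order, which is unique up to conjugacy. The \emph{type} of a point is its period together with the rotation angle of its first return map. A point is \emph{singular} if this angle is non-zero.

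\begin{prop}\label{periodic}
For a periodic class, one can find in polynomial time either an invariant multicurve, or the order of $f$ and the types of all punctures and singular points.
\end{prop}

\begin{proof}
Fix an oriented edge $\alpha$ and put $\alpha_j=f^j(\alpha)$, where $j$ is taken modulo the order of $f$. We claim that either $\alpha$, or a unicorn arc of some pair $(\alpha,\alpha_j)$, has an orbit in which no two arcs cross.

To see this, choose a hyperbolic metric for which $f$ is an isometry, and parametrize the arcs so that $\alpha_j(t)=f^j(\alpha(t))$. Suppose two of them cross. Let $\tau$ be the least number for which the rays $\alpha_j(-\infty,\tau]$ are not pairwise disjoint. There are two cases.

\smallskip\noindent\emph{Case A: $k\geqslant2$ rays have a common tip.}
A rotation of order $k$ about this point permutes them. The point is not interior to another ray, since then it would be interior to $k$ rays, contrary to the choice of $\tau$. If $k=2$, the two rays form a whole arc $\alpha_j$, and no two of these arcs cross, which we have excluded. So $k\geqslant3$. Two consecutive rays form a unicorn arc. Pushing each of its images into the sector it bounds makes them disjoint.

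\smallskip\noindent\emph{Case B: all tips are distinct.}
Then $\alpha_j(\tau)=\alpha(s)$ for some $j$ and some $s<\tau$, and exactly one tip lands on each ray. Take the unicorn arc $u=\alpha(-\infty,s]\cup\alpha_j(-\infty,\tau]$. Its images overlap only along the segments $\alpha_i(-\infty,s]$. Each such segment is used by $f^i(u)$, which turns off at $\alpha_i(s)$, and by $f^{i-j}(u)$, which goes straight on. Pushing the former to the side to which it turns makes all images disjoint. This proves the claim.

\smallskip
By Lemma~\ref{records} and (T1), we can list and test all the candidates. This gives an invariant system $U$ of disjoint arcs. Compute the boundary curves of a regular neighborhood of its closure by (T3). If some of them are essential and non-peripheral, they give an invariant multicurve.

Otherwise $U$ cuts $M$ into discs with at most one puncture each, and $f$ is an automorphism of this cell decomposition. Its action on oriented edges is known from (T3). All punctures and singular points are vertices, midpoints of edges, or centers of faces, and their types can be read off.
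\end{proof}

J.\,Nielsen \cite{nielsen} proved that finite order homeomorphisms of a closed connected surface are conjugate if they have the same order and the same multiset of types of singular points. We also need to control the punctures.

\begin{lemm}\label{shift}
Let $g,g'$ be homeomorphisms of the same finite order $n$ of connected surfaces of the same genus. Suppose they have the same multiset of types of singular points other than punctures. Then any type-preserving bijection $b$ between the punctures such that $bg=g'b$ is induced by a conjugacy.
\end{lemm}

\begin{proof}
Let $X$ be the quotient by $g'$, and let $E\subset X$ be the image of the punctures and singular points. Let $\omega:H_1(X\setminus E)\to\mathbb Z/n$ be the monodromy, and let $r_y$ be its value on the loop around $y\in E$. The number $r_y$ carries the same information as the type of a point over $y$. A homeomorphism preserving $\omega$ lifts to one commuting with $g'$.

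Start with Nielsen's conjugacy. Moving regular points of $X$ by isotopies, and exchanging points with equal $r_y$ by half-twists, we make it agree with $b$ on the level of orbits. It remains to shift the fiber over any one $y\in E$ while fixing the other fibers over $E$. The shifts that can be realized form a subgroup $H\subset\mathbb Z/n$ containing $r_y$.

Fix a prime $p\mid n$, and let $n'$ be the part of $n$ prime to $p$. It suffices to find an element of $H$ not divisible by $p$. We may assume $p\mid r_y$. Note that if $p\nmid u$, then every multiple of $n'$ in $\mathbb Z/n$ is a multiple of $u$.

Suppose that $p\nmid r_z$ for some $z\in E$. Twist $n'$ times along the boundary of a disc meeting $E$ in $\{y,z\}$. This preserves $\omega$. The lift that is the identity outside the disc shifts both fibers by $\pm n'(r_y+r_z)$. This is a multiple of $r_z$, so it acts trivially over $z$. It is not divisible by $p$.

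Otherwise $\omega$ modulo $p$ is a non-zero class on $X$. So there is a non-separating simple curve $a$ with $\omega(a)=u$ and $p\nmid u$. Let $a'$ be parallel to $a$, with $y$ the only point of $E$ between them, so that $\omega(a')=u+r_y$. Choose $j$ with $ju=n'(u+r_y)$. Twist $n'$ times along $a'$ and $-j$ times along $a$. This preserves $\omega$. The lift that is the identity outside the annulus shifts the fiber over $y$ by $\pm n'(u+r_y)$, which is not divisible by $p$.
\end{proof}

\section{Pseudo-Anosov classes}\label{pa-sec}
Let $f$ be pseudo-Anosov, and let $f(F)=\lambda F$ with $\lambda>1$. Normalize the coordinates $x$ of $F$ by $\sum x_e=1$.

\subsection{The invariant lamination}
\begin{lemm}\label{gap}
There is a moderate $B$ such that, for every form $L$ of norm at most $R$, either $L(x)=0$ or $|L(x)|\geqslant(RB)^{-N}$.
\end{lemm}

\begin{proof}
Take a cell containing $F$, with matrix $A$. Then $\lambda$ is an algebraic integer of degree at most $N$, and its conjugates are moderate. The solutions of $Ay=\lambda y$ in the cell form the ray through $x$. This ray is cut out by $N-1$ linear equations whose coefficients lie in $\mathbb Z[\lambda]$ and have moderate conjugates.

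By Cramer's rule the ray contains a point $y\in\mathbb Z[\lambda]^N$ with moderate conjugates. If $L(y)\ne0$, the product of the conjugates of $L(y)$ is a non-zero integer. The bound follows.
\end{proof}

\begin{prop}\label{compute-F}
The number $\lambda$ and the vector $x\in\mathbb Q(\lambda)^N$ can be computed in polynomial time.
\end{prop}

\begin{proof}
Put $T^*=f^K(T)$. Every edge of $T^*$ has intersection at most $\lambda^{-K}$ with $F$. We show that, for a suitable small $K$, the triangulation $T^*$ singles out a cell containing $F$.

Lift the quadrilateral of one of the flips. Its vertices $p_1,\ldots,p_4$ cut the circle into intervals $I_j=(p_j,p_{j+1}]$. Let $a$ be the measure of the leaves of $F$ joining $I_1$ to $I_3$, and let $b$ be that of the leaves joining $I_2$ to $I_4$. At most one of $a,b$ is non-zero. The two terms under the maximum in \eqref{ptolemy} differ by $2(a-b)$. By Lemma~\ref{gap} and (F2), there is an explicit small $K$ such that each of $a,b$ is either zero or greater than $\lambda^{-K}$.

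Take a polygon made of lifted triangles of $T^*$ that has all the $p_j$ among its vertices. Color each vertex by the index of its interval. Exactly one boundary edge has colors $\{1,2\}$. By parity, some triangle has exactly one such side. Its third vertex has color $3$ or $4$. So some lifted edge of $T^*$ joins $I_1$ to $I_3$, or joins $I_2$ to $I_4$.

This edge passes through the quadrilateral. Hence we can tell which case occurs from the normal coordinates of $T^*$ with respect to the current triangulation, which are given by (T1). In the first case the edge crosses all leaves joining $I_2$ to $I_4$. So $b\leqslant\lambda^{-K}$, and therefore $b=0$. In the second case $a=0$.

We thus know the larger term at every flip, and hence a cell containing $F$, with its matrix $A$. For each real eigenvalue $\mu>1$ of $A$, use (T5) to look for a point $y$ of the cell with $Ay=\mu y$ and $\sum y_e=1$. The only solution is $\mu=\lambda$, $y=x$.
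\end{proof}

\subsection{Frames and codes}
Each puncture lies in a complementary region of $F$, which is a once-punctured ideal polygon. Call the sides of these regions \emph{gates}. There are at most $2N$ gates. They correspond to the separatrices of the transverse invariant foliation that issue from punctures.

For a gate $\sigma$, let $S_\sigma(t)$ be the band system of $F$ whose base is the initial segment of measure $t$ of this separatrix. The class $f$ takes $S_\sigma(t)$ to $S_{f(\sigma)}(t/\lambda)$.

Call $t$ \emph{admissible} if a singular leaf reaches the far end of the base before meeting its interior. A step takes an admissible value to the largest division point, which is the next smaller admissible value. There are no ties, since the invariant foliations have no saddle connections. No run lasts forever.

\begin{defi}
A \emph{frame} is a pair $(\sigma,t)$ such that $t$ is admissible and a new run starts at $t$. Its \emph{code} consists of:
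\begin{enumerate}
\item the number $\lambda$;
\item the order and pairing of the band ends on the two sides of the base of $S_\sigma(t)$;
\item the widths of the bands divided by $t$;
\item the list of complementary regions that contain punctures;
\item the permutation of their sides induced by $f$.
\end{enumerate}
The order of the band ends also gives a canonical \emph{numbering} of the punctures.
\end{defi}

A conjugacy takes frames to frames, preserving codes and numberings. In particular, $f$ acts on its own frames.

\begin{prop}\label{codes}
If a frame of $f$ and a frame of $f'$ have the same code, then some conjugacy from $f$ to $f'$ matches their numberings. A list of frames meeting every $f$-orbit, with their codes and numberings, can be computed in polynomial time.
\end{prop}

\begin{proof}
Equal codes give a homeomorphism between the unions of the bands. It extends over the complementary discs to a homeomorphism $h$ that matches the numberings and takes $F$ to a multiple of $F'$. The class $f'^{-1}hfh^{-1}$ preserves the measured lamination $F'$ and each of its gates. So, for very small $t$, it preserves the base and every band of $S_\sigma(t)$ up to isotopy. Hence it is trivial. This proves the first claim.

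For the second, we replace separatrices by segments of edges. Let $\widetilde\sigma$ be a lifted gate of the region around a vertex $p$. Let an edge $\widetilde e$ cross it, and let $q$ be the end of $\widetilde e$ beyond $\widetilde\sigma$. Suppose that $pq$ crosses a moderate number of edges. Denote by $J(t)$ the segment of $e$ of measure $t$ that starts at the gate and leads away from the region.

\begin{lemm}\label{return}
There is a moderate $C$ such that, for $t\leqslant1/C$:
\begin{enumerate}
\item the band system with base $J(t)$ is isomorphic to $S_\sigma(t)$;
\item every leaf segment crossing $T$ more than $C/t$ times meets $J(t)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $k\leqslant2N$ with $f^k(\sigma)=\sigma$. Put $\Lambda=\lambda^k$, and let $\varphi$ be the lift of $f^k$ that fixes $p$ and $\widetilde\sigma$. The leaves separating $p$ from both $q$ and $\varphi(q)$ have measure
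$$\tfrac12\bigl(d_x(p,q)+d_x(p,\varphi(q))-d_x(q,\varphi(q))\bigr)>0.$$
By Lemmas~\ref{forms} and~\ref{gap}, the reciprocal of this number is moderate. For smaller $t$, the segment $f^k(J(t))$ slides along the leaves onto $J(t/\Lambda)$.

An edge met during this slide crosses $pq$, $p\varphi(q)$, or $\varphi(\widetilde e)$, or it ends at one of $p,q,\varphi(q)$. By (F4), each leaf meets at most $D$ such edges, where $D$ is moderate.

Suppose a leaf returns to $J(t)$ within $2D$ crossings. Near this leaf the return map is $y\mapsto\pm y+L(x)/2$ for a form $L$ of moderate norm, and $|L(x)|\leqslant4t$. We have $L(x)\ne0$, because there are no closed leaves, and because $L(x)/2$ is the sum of the two positions when the sign is minus. By Lemma~\ref{gap} this is impossible once $t\leqslant1/C$.

Thus the slide does not change the order of returns. It follows that the band system on $J(t/\Lambda)$ is the one on $J(t)$ scaled by $\Lambda^{-1}$. The systems $S_\sigma(t)$ have the same property. For all sufficiently small $t$ the two families coincide, again by sliding. This proves the first claim.

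The edges of $T$ have total measure $1$. So some leaf starting in $J(t)$ returns to it in the same direction within $2/t+1$ crossings. Closing it along $J(t)$ gives an essential curve $c$, which is non-peripheral by (F4). By (F3), the curves $f^{kj}(c)$, $0\leqslant j\leqslant2N$, fill the surface. After sliding, each of them consists of a part of $J(t)$ and a leaf segment. Their total number of crossings is at most $C'/t$ with $C'$ moderate.

Let $G$ be the union of $J(t)$ and these leaf segments. Its complementary regions are discs and once-punctured discs. A leaf segment avoiding $J(t)$ lies either in $G$ or in one such region. In the universal cover, every edge it crosses meets the boundary of the region. For a disc these edges are distinct. For a punctured disc, (F4) allows at most two from each orbit of the stabilizer. So the segment has $O(C'/t)$ crossings.
\end{proof}

We return to the proof of Proposition~\ref{codes}. Start with the band system whose bases are the edges of $T$. Mark on its boundary the points where the edges leave the punctured regions. Steps only slit the union of the bands, so the marks persist.

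Choose an end of an edge $e$. It defines a gate $\sigma$ and segments $J(t)$ as above. Remove all other bases by steps. Then shorten $e$ from its other end until its length is less than $t_1=\lambda^{-8N}/C$.

Until the last step, the bases contain $J(t_1)$. Every division point, and every new end of a base, is obtained by prolonging an original division point along the leaves without crossing the interior of $J(t_1)$. By Lemma~\ref{return} this takes a moderate number of crossings. So all widths are half the values of forms of moderate norm, and Lemma~\ref{gap} bounds them from below.

By Lemma~\ref{runs} the whole procedure takes polynomial time. The frames at $\sigma$ are periodic under division by $\Lambda\leqslant\lambda^{2N}$, and we pass through a full period of them.

The resulting system displays all complementary regions of $F$. The marks show which regions contain which punctures, and through which gate each end of an edge passes. Every gate $\sigma'$ now crosses $e$ at a division point. By Lemma~\ref{return}, this point is joined to the corresponding puncture along the boundary of the region with a moderate number of crossings. So the lemma applies to $\sigma'$ too. Cut the base at this point, slit the band on its other side lengthwise, and repeat the procedure. This gives the frames at $\sigma'$.

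It remains to find the action of $f$ on gates. Run the first procedure for every triangulation $T_j$ of the presentation. It gives the cyclic list of gates at each puncture, and the gate crossed by each end of an edge. Consecutive triangulations share an end of an edge at every puncture, so these lists can be identified along the sequence. The isomorphism $T_\ell\to T$ then gives the permutation.
\end{proof}

\section{Comparing mapping classes}\label{compare-sec}
\subsection{Proof of Theorem~\ref{pieces}}\label{decomp-subsec}
We maintain a cut surface and a presentation of the induced class. Take a component that has not been treated yet, and let $g$ be the first return map to it. Apply Proposition~\ref{periodic} if $g$ is periodic, and Proposition~\ref{reduce} otherwise. If the latter fails, then $g$ is pseudo-Anosov, and Proposition~\ref{compute-F} gives its stretch factor. If either algorithm finds a multicurve, cut along its $f$-orbit using Lemma~\ref{cut}.

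There are at most $N$ cuts, and neither $N$ nor $\ell$ ever grows. So we reach an adequate multicurve in polynomial time. Its coordinates in $T$ are obtained by composing the linear maps of Lemma~\ref{cut}. Compute its screw numbers by Lemma~\ref{screw}, and delete curves according to (S3). What remains is the canonical reduction system $\Gamma$.

A periodic component $Y$ of $M_\Gamma$ is glued from pieces whose data were found in Proposition~\ref{periodic}. Its genus is computed from the Euler characteristic, and the period of a generic point is the same as in any of its pieces.

To find the singular points of $Y$, represent the map by an isometry. Those off the deleted curves are the singular points of the pieces. A deleted curve of period $m$ contains singular points only if $f^m$ reverses it. In that case it contains exactly two, each of period $m$ and angle $\pi$. So we know the types of all punctures and singular points of $Y$.

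On a connected surface, periodic classes are now compared by Lemma~\ref{shift}. Pseudo-Anosov classes are conjugate if and only if their lists from Proposition~\ref{codes} share a code.\qed

\subsection{The graph $G(f)$}
Let $\pi$ be the permutation of the punctures of $M_\Gamma$ induced by $f_\Gamma$. Consider a pseudo-Anosov component of period $m$, and a frame of its first return map with code $c$ and numbering $p_1,\ldots,p_r$. The \emph{pattern} of the frame is the pair $(m,c)$ together with the set of tuples
$$\{(\pi^n(p_1),\ldots,\pi^n(p_r)):n\in\mathbb Z\}.$$
Frames in one $f_\Gamma$-orbit have the same pattern. So Proposition~\ref{codes} lists all patterns, and their number is small.

The set of tuples may be exponentially large, but it is determined by its projections to pairs of coordinates. Indeed, a tuple $(q_1,\ldots,q_r)$ belongs to the set if and only if the conditions $q_i=\pi^n(p_i)$ have a common solution $n$. Each solvable condition is a congruence, and congruences have a common solution if any two of them do.

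Define a finite structure whose elements are the punctures of $M_\Gamma$ and the distinct patterns. It records:
\begin{enumerate}
\item the permutation $\pi$, and the partition of the punctures into components;
\item the pairs of new punctures, labeled by screw numbers;
\item for a puncture of a periodic component, its type, the period and genus of the component, the order of the first return map, and the multiset of types of the singular points of the component that are not punctures;
\item for a pattern $v$, its label $(m,c)$, and for all $i,j$ the set of triples $(v,\pi^n(p_i),\pi^n(p_j))$, labeled by $(i,j)$.
\end{enumerate}
This structure has small size and is computable in polynomial time. Its relations have arity at most three, so the standard encoding turns it into a graph $G(f)$ with the same isomorphisms.

\subsection{Proof of Theorem~\ref{main}}
All the data above are canonical, so conjugate classes have isomorphic graphs.

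Conversely, let $b$ be an isomorphism between the structures of $f$ and $f'$. Choose a component $Y$ in each $f_\Gamma$-orbit, and let $Y'$ be the component containing the images of its punctures. The two components have the same period. We need a homeomorphism $h_Y:Y\to Y'$ that conjugates the first return maps and induces $b$.

If $Y$ is periodic, it is given by Lemma~\ref{shift}. If $Y$ is pseudo-Anosov, take a frame in $Y$ with numbering $p_1,\ldots,p_r$. The isomorphism sends its pattern to a pattern of $f'$ with the same label. Every pair $(b(p_i),b(p_j))$ lies in the corresponding projection of that pattern. So the whole tuple $(b(p_1),\ldots,b(p_r))$ belongs to it. This tuple is therefore the numbering of a frame in $Y'$ with the same code, and Proposition~\ref{codes} gives $h_Y$.

Extend $h_Y$ to $f_\Gamma^j(Y)$ as $(f'_{\Gamma'})^jh_Yf_\Gamma^{-j}$. We obtain a conjugacy from $f_\Gamma$ to $f'_{\Gamma'}$ that induces $b$. It matches the pairs of new punctures and their screw numbers. By Lemma~\ref{glue}, the classes $f$ and $f'$ are conjugate.

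For the reduction in the other direction, let $n\geqslant4$. Take $n$ spheres with one puncture each, and join every two of them by a tube. Bound each tube by loops based at the two punctures and divide it into two triangles. Triangulate the remaining $(n-1)$-gons in any way. The Dehn twist $t_{ij}$ along the core of a tube is presented by one flip, and so is its inverse. For a graph $H$ on $\{1,\ldots,n\}$, put
$$f_H=\prod_{ij\in H}t_{ij}\prod_{ij\notin H}t_{ij}^{-1}.$$

A conjugacy from $f_H$ to $f_{H'}$ permutes the cores of the tubes and preserves the signs of the twists. So it permutes the spheres by an isomorphism $H\to H'$. Conversely, every permutation of the spheres is induced by a homeomorphism permuting the tubes. Thus $f_H$ and $f_{H'}$ are conjugate if and only if $H\cong H'$.\qed

\section{A concluding remark}\label{concl-sec}
The lower bound holds without punctures as well, with the same multitwists. The upper bound is proved here only for punctured oriented surfaces. Punctures provide the convex cone $\mathscr K$ in Section~\ref{red-sec} and the starting points of the rays in Section~\ref{per-sec}. On a closed surface, Section~\ref{compare-sec} would apply as soon as one invariant multicurve, or a canonical finite invariant set of points, had been found. Can one of these always be found in time polynomial in the genus and the length of the input? If so, Theorem~\ref{main} should extend to closed surfaces.

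\end{document}
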